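# Complex equiangular lines with a fixed angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_\alpha(d)$ be the maximum number of equiangular lines in $\mathbb C^d$ with common angle $\arccos\alpha$. We determine $\lim_{d\to\infty}N_\alpha(d)/d$ for every $\alpha\in(0,1)$. The limit always lies between $2$ and $4$, and it equals $4$ only for $\alpha=1/3$. We also prove that $N_\alpha(d)\le\max\{(\alpha^{-2}-1)^2,Cd\}$ for all $\alpha$ and $d$, with an absolute constant $C$. The best previous coefficient of $d$ was $1+1/\alpha$.

## 1. Introduction

Unit vectors $v_1,\dots,v_n\in\mathbb C^d$ span *equiangular lines with angle $\arccos\alpha$* if $|v_i^*v_j|=\alpha$ for all $i\ne j$. Let $N_\alpha(d)$ be the largest possible $n$, and let $N^{\mathbb R}_\alpha(d)$ be the corresponding number for $\mathbb R^d$. Throughout, $0<\alpha<1$ and
$$\lambda=\frac{1-\alpha}{2\alpha},\qquad m=\frac1{\alpha^2}-1 .$$

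### Previous results

The real problem was posed by Lemmens and Seidel [LS]. After work of Bukh [Bu] and of Balla, Dräxler, Keevash and Sudakov [BDKS], Jiang and Polyanskii [JP] introduced the *spectral radius order* $k(\lambda)$, the least order of a graph with spectral radius $\lambda$. They proved that
$$N^{\mathbb R}_\alpha(d)/d\to k(\lambda)/(k(\lambda)-1)$$
for $\lambda\le\sqrt{2+\sqrt5}$, the limit being $1$ if no such graph exists. Jiang, Tidor, Yao, Zhang and Zhao [JTYZZ] proved this for all $\lambda$. See [Ba, BB, GL] for later refinements.

The complex problem has remained open. Delsarte, Goethals and Seidel [DGS] proved that $N_\alpha(d)\le d^2$, and that $N_\alpha(d)\le d(1-\alpha^2)/(1-d\alpha^2)$ when $d<\alpha^{-2}$. For larger $d$, the best bound we know of is due to Balla [Ba]:
$$N_\alpha(d)\le\max\Big\{m^2,\ \frac{1+\alpha}{\alpha}\,d+\frac{3(1+\alpha)}{\alpha^3}\Big\}\qquad\text{for all }\alpha,d. \tag{1}$$
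He also showed that $N_\alpha(d)\le m^2$ for $d\le(1-O(\alpha))\alpha^{-3}$. From below, $N_\alpha(d)\ge N_\alpha^{\mathbb R}(d)\ge d$.

### New results

**Theorem 1.** *For every $\alpha\in(0,1)$,*
$$\lim_{d\to\infty}\frac{N_\alpha(d)}{d}=\begin{cases}2,& 1/2<\alpha<1,\\[2pt] 3,& 1/3<\alpha\le 1/2,\\[2pt] 2+\dfrac{2}{\lceil\lambda\rceil},&0<\alpha\le 1/3.\end{cases}$$

Thus the limit is $4$ at $\alpha=1/3$, is $3$ on the rest of $[1/5,1/2]$, is $8/3$ on $[1/7,1/5)$, and so on. In contrast to the real case, the algebraic nature of $\alpha$ plays no role. The coefficient in (1) is sharp for $\alpha=1/2$ and $\alpha=1/3$, and Theorem 1 improves it for every other $\alpha$.

Our second theorem holds in all dimensions.

**Theorem 2.** *There is an absolute constant $C$ such that, for all $\alpha\in(0,1)$ and $d\ge1$,*
$$N_\alpha(d)\le 4d+C\alpha^{-4}\qquad\text{and}\qquad N_\alpha(d)\le\max\{m^2,\,Cd\}.$$

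The coefficient $4$ is optimal by Theorem 1. The order $\alpha^{-4}$ is also optimal: for each prime power $q$, König constructed $q^2+q+1$ lines in $\mathbb C^{q+1}$ with $\alpha=\sqrt q/(q+1)$ (see [JW, Ba]).

Theorem 2 also gives exact values. Suppose $m$ is an integer and $\mathbb C^m$ contains $m^2$ equiangular lines (a SIC-POVM). Then
$$N_{1/\sqrt{m+1}}(d)=m^2\qquad\text{for } m\le d\le m^2/C .$$
This range is optimal up to the constant. The range obtained in [Ba] was $d\le(1-o(1))m^{3/2}$.

### Method

The key idea of [JP] is that positive semidefiniteness forbids, in an auxiliary graph, every bounded subgraph of spectral radius above $\lambda$. Perron–Frobenius theory then shows that the rank drops by at most one per component, and only on components large enough to have spectral radius $\lambda$.

We apply this idea to a weighted graph obtained from the real part of the Gram matrix (Section 2). Taking the real part can double the rank. The weights may be arbitrarily small and the graph may be complete, so we need a new multiplicity bound (Section 3). For $\lambda<1$, the imaginary part forbids further subgraphs (Section 4). Section 5 gives matching constructions, and Section 6 proves Theorem 2.

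We write $J$ for the all-ones matrix, $\mathbf 1$ for the all-ones vector, $e_j$ for standard basis vectors and $\|\cdot\|_F$ for the Frobenius norm. Real and imaginary parts of matrices are taken entrywise. PSD means positive semidefinite.

## 2. The weighted graph of a system of lines

Let $G=(v_i^*v_j)$ be the Gram matrix of $n$ equiangular unit vectors in $\mathbb C^d$. Define $W$ by
$$\operatorname{Re}G=2\alpha(\lambda I-W)+\alpha J. \tag{2}$$
Then $W$ is symmetric with zero diagonal, and $W_{ij}=(\alpha-\operatorname{Re}G_{ij})/(2\alpha)\in[0,1]$ for $i\neq j$. Since $\operatorname{Re}G=(G+\overline G)/2$ has rank at most $2d$,
$$\operatorname{rank}(\lambda I-W)\le 2d+1. \tag{3}$$

The matrix $W$ depends on the phases of the $v_i$. The next lemma chooses them well. It is an adaptation of Balla's projection method [Ba], and we include the proof.

**Lemma 3.** *There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose $n>m^2$ and $\varepsilon:=1/(\alpha^3n)\le\varepsilon_0$. After multiplying the $v_i$ by suitable unit scalars, there is $t\in\mathbb R^n$ such that:*

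1. *$G-tt^T$ is PSD;*
2. *$t_j=\sqrt\alpha\,(1+O(\varepsilon))$ for all $j$;*
3. *every row sum of $2\alpha W$ is at most $(1+O(\varepsilon))(1+\alpha^{-2})/2$.*

*The implied constants are absolute.*

*Proof.* Let $\sigma$ be the largest eigenvalue of $\sum_i v_iv_i^*$, and hence of $G$, and let $u$ be a corresponding unit eigenvector of $\sum_i v_iv_i^*$. Choose the phases so that $t_i:=v_i^*u\ge0$. Then $Gt=\sigma t$ and $\|t\|^2=\sigma$. The matrix $G-tt^T$ is the Gram matrix of the vectors $v_i-t_iu$, which proves part 1.

In the Frobenius inner product, the matrices $v_iv_i^*$ have Gram matrix $Q=\alpha^2(mI+J)$, and
$$Q^{-1}=\frac1{\alpha^2m}\Big(I-\frac{J}{n+m}\Big).$$
Fix $j$. The matrix $v_ju^*$ has norm $1$, and its inner product with $v_iv_i^*$ is $z_i=G_{ij}t_i$. Projecting it onto the span of the $v_iv_i^*$ gives $z^*Q^{-1}z\le1$. Since $\sum_i z_i=\sigma t_j$ and $\sum_i|z_i|^2=\alpha^2\sigma+\alpha^2mt_j^2$, this says
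$$\Big(\frac{\sigma^2}{n+m}-\alpha^2m\Big)t_j^2\ge\alpha^2(\sigma-m). \tag{4}$$

Write $\sigma=\alpha(n+m)\xi$. Summing (4) over $j$ gives $\varphi(\xi)\ge0$, where
$$\varphi(x)=x^3-x+\frac{nm}{\alpha(n+m)^2}.$$
We have $\operatorname{tr}G^2=\alpha^2n(n+m)$ and $\sigma^2\le\operatorname{tr}G^2\le\sigma n$, so $\alpha\le\xi\le1$. For $\varepsilon\le1/4$,
$$\varphi(\alpha)=-\frac{\alpha^3m(n-1)(n-m^2)}{(n+m)^2}<0,\qquad \varphi(1-\varepsilon)\le-\varepsilon(1-\varepsilon)(2-\varepsilon)+\varepsilon<0 .$$
As $\varphi$ is convex on $[0,\infty)$, we get $\xi>1-\varepsilon$. Hence $\sigma=\alpha n(1+O(\varepsilon))$ and $(m+1)/\sigma=O(\varepsilon)$.

Put $\tau=\alpha\sqrt{n/\sigma}=\sqrt\alpha(1+O(\varepsilon))$. The left side of (4) is at most $\sigma^2t_j^2/n$, so
$$t_j\ge\tau\sqrt{1-m/\sigma}. \tag{5}$$
By (2) and $\alpha\sum_it_i\le\alpha\sqrt{n\sigma}=\sigma\tau$,
$$0\le2\alpha(Wt)_j=(1-\alpha-\sigma)t_j+\alpha\sum_it_i\le t_j+\sigma(\tau-t_j). \tag{6}$$
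Thus $t_j\le\tau\sigma/(\sigma-1)$, which together with (5) proves part 2.

By (5), $\sigma(\tau-t_j)\le(1+O(\varepsilon))\tau m/2$. Dividing (6) by $\min_it_i$ therefore bounds the $j$th row sum of $2\alpha W$ by $(1+O(\varepsilon))(1+m/2)$. This is part 3. ∎

## 3. Eigenvalue multiplicity in weighted graphs

Condition (ii) below is our form of the forbidden subgraph principle of [JP]. It implies that every subgraph on $s$ vertices has spectral radius at most $\lambda+Ks/n$.

**Proposition 4.** *Fix $K\ge\lambda>0$, $\gamma>0$ and an integer $k\ge2$. Let $W$ be a symmetric nonnegative $n\times n$ matrix with zero diagonal. Suppose that:*

*(i) every row sum of $W$ is at most $K$;*

*(ii) $q(x):=x^T(\lambda I-W)x\ge-K\|x\|_1^2/n$ for all $x\in\mathbb R^n$;*

*(iii) every principal submatrix of order less than $k$ has spectral radius at most $\lambda-\gamma$.*

*Then, as $n\to\infty$,*
$$\dim\ker(\lambda I-W)\le \frac nk+O\Big(\frac{n}{(\log n)^{1/(4k-2)}}\Big),$$
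*where the implied constant depends only on $K,\lambda,\gamma,k$.*

The idea of deleting a net comes from [JTYZZ], and nets covering only part of the graph appear in [BB]. In place of their count of closed walks, we bound the diagonal entries of a spectral projection directly.

*Proof.* Let $\ell=\lfloor\frac14\log_2n\rfloor$ and $\delta=\ell^{-1/(4k-2)}$. Call a pair $ij$ *heavy* if $W_{ij}\ge\delta$. Write $W=W_0+W_1$, where $W_0$ keeps exactly the heavy entries. Let $U$ be the union of those components of the heavy graph that have at least $k$ vertices.

Take a maximal family of disjoint connected $k$-vertex sets in the heavy graph, and let $R$ consist of one vertex from each. Then $|R|\le n/k$. Each vertex of $U$ lies in a connected $k$-set, and this set meets a member of the family. So each vertex of $U$ is joined to $R$ by a heavy path of length at most $2k-2$.

Let $P$ be the orthogonal projection onto
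$$E=\{x:\ Wx=\lambda x,\ x|_R=0\}.$$
Then $\dim\ker(\lambda I-W)\le n/k+\operatorname{tr}P$. It suffices to show that $\operatorname{tr}P=O(\delta n)$.

*Vertices outside $U$.* We have $(\lambda I-W_0)P=W_1P$. The matrix $W_0$ is block diagonal with respect to the heavy components. By (iii) and monotonicity of the spectral radius, each block of $\lambda I-W_0$ outside $U$ has least eigenvalue at least $\gamma$. Row $i$ of $P$ has squared norm $P_{ii}$. Hence
$$\gamma^2\sum_{i\notin U}P_{ii}\le\|W_1P\|_F^2\le\|W_1\|_F^2\le\delta Kn. \tag{7}$$

*Vertices in $U$.* If $i\in R$, then $P_{ii}=0$. Fix $i\in U\setminus R$. Let $W'$ be $W$ with the rows and columns in $R$ replaced by zeros, and put
$$M=\Big(\frac{KI+W'}{K+\lambda}\Big)^{\ell},\qquad f=Me_i .$$
By (i), $M$ is PSD and entrywise nonnegative, with column sums at most $2^\ell\le n^{1/4}$. It acts as the identity on $E$, so $M-P$ is PSD. Therefore
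$$f\ge0,\qquad f|_R=0,\qquad \|f\|_1\le n^{1/4},\qquad f_i\ge P_{ii}.$$
By the spectral theorem for $W'$,
$$q(f)=e_i^TM(\lambda I-W')Me_i\le(K+\lambda)\max_{z\ge0}z^{2\ell}(1-z)\le\frac{K+\lambda}{2\ell}.$$

Let $\eta=\ell^{-1/2}$. For any vertex $j$, condition (ii) applied to $f+\eta e_j$ gives
$$q(f)+2\eta\big(\lambda f_j-(Wf)_j\big)+\lambda\eta^2\ge-4Kn^{-1/2}.$$
Hence $(Wf)_j\le\lambda f_j+O(\eta)$. Since $f\ge0$, every heavy pair $jj'$ satisfies
$$\delta f_{j'}\le\lambda f_j+O(\eta).$$
Apply this along a heavy path of length at most $2k-2$ from $R$, where $f$ vanishes, to $i$. We obtain
$$P_{ii}\le f_i=O\big(\eta\,\delta^{-(2k-2)}\big)=O(\delta).$$
Together with (7), this proves $\operatorname{tr}P=O(\delta n)$. ∎

## 4. The upper bound in Theorem 1

Fix $\alpha$; implied constants in this section may depend on it. Take a system of $n=N_\alpha(d)\ge d$ lines with $d$ large, and apply Lemma 3. The row sums of $W$ are $O(1)$, which is condition (i) of Proposition 4.

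The matrix $B=(G-tt^T)/(1-\alpha)$ is PSD, and $t_it_j=\alpha+O(1/n)$. For $i\ne j$, the condition $|G_{ij}|=\alpha$ gives $|G_{ij}-\alpha|^2=4\alpha^2W_{ij}$. Thus, for $i\ne j$,
$$B_{ii}=1+O(1/n),\qquad \operatorname{Re}B_{ij}=-\frac{W_{ij}}\lambda+O(1/n),\qquad |B_{ij}|^2=\frac{W_{ij}}{\lambda^2}+O(1/n). \tag{8}$$
Since $\operatorname{Re}B$ is PSD, condition (ii) holds for some $K=K(\alpha)$. The $2\times2$ principal minors of $B$ give
$$W_{ij}\le\lambda^2+O(1/n). \tag{9}$$

We now verify (iii) for large $n$.

**Case $\lambda\ge1$.** Take $k=\lceil\lambda\rceil+1$. The entries of $W$ are at most $1$, so a principal submatrix of order less than $k$ has spectral radius at most $\lceil\lambda\rceil-1<\lambda$.

**Case $1/2\le\lambda<1$.** Take $k=3$. By (9), a principal submatrix of order at most $2$ has spectral radius at most $\lambda^2+O(1/n)$, and $\lambda^2<\lambda$.

**Case $\lambda<1/2$.** Here (iii) holds for every fixed $k$. By the Schur product theorem, the matrix $(B_{ij}^2)$ is PSD. By (8) and (9), for $i\ne j$,
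$$\operatorname{Re}(B_{ij}^2)=2(\operatorname{Re}B_{ij})^2-|B_{ij}|^2\le-\frac{1-2\lambda^2}{\lambda^2}W_{ij}+O(1/n).$$
So every nonnegative unit vector $x$ with fewer than $k$ nonzero entries satisfies
$$0\le\sum_{i,j}x_ix_j\operatorname{Re}(B_{ij}^2)\le1-\frac{1-2\lambda^2}{\lambda^2}\,x^TWx+O(k/n).$$
By the Perron–Frobenius theorem, principal submatrices of order less than $k$ have spectral radius at most $\lambda^2/(1-2\lambda^2)+O(k/n)$. Finally, $\lambda^2/(1-2\lambda^2)<\lambda$ because $(2\lambda-1)(\lambda+1)<0$.

In each case, Proposition 4 and (3) give $n-n/k-o(n)\le2d+1$. Hence
$$\limsup_{d\to\infty}\frac{N_\alpha(d)}d\le\frac{2k}{k-1}.$$
In the last case we let $k\to\infty$. The three cases correspond to $\alpha\le1/3$, to $1/3<\alpha\le1/2$ and to $\alpha>1/2$. This proves the upper bound. ∎

## 5. The lower bound in Theorem 1

We start with an example for $\alpha=1/3$. Take a real Hadamard matrix of order $r\ge4$, and let $w_1,\dots,w_r$ be its rows divided by $\sqrt r$. In $\mathbb C^{r+2}$, choose unit vectors $u,u'$ orthogonal to $\mathbb C^r$ with $u^*u'=\sqrt{1-4/r}$. The $4r$ vectors
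$$\frac{u\pm\sqrt2\,e_j}{\sqrt3},\qquad\frac{u'\pm\mathrm i\sqrt2\,w_j}{\sqrt3}$$
are equiangular with $\alpha=1/3$. Two copies of the optimal real configuration thus fit into almost the same space. Extra coordinates are attached to unbiased bases in a similar way in [JW].

We now carry out such a doubling for every angle.

### 5.1 Seeds

Let $\omega=e^{2\pi\mathrm i/k}$, and for $j\in\mathbb Z_k$ let $\chi_j=(\omega^{ja})_{a\in\mathbb Z_k}$. Let $Z$ be the cyclic permutation matrix with $Z\chi_j=\omega^j\chi_j$.

A *seed of order $k$* is a PSD Hermitian circulant $k\times k$ matrix $S$, with eigenvalues $S\chi_j=g_j\chi_j$, such that:

* $S_{aa}=2\lambda$, and $|1+S_{ab}|=1$ for $a\ne b$;
* either $g_j>0$ for all $j\ne0$, or $g_jg_{-j}=0$ for all $j$.

Put $\nu(S)=\#\{j:\ g_j+g_{-j}>0\}$. For every $\lambda$, the matrix $(2\lambda)$ is a seed with $k=\nu=1$.

**Lemma 5.** *Let $k=3$ if $1/2\le\lambda<1$, and $k=\lceil\lambda\rceil+1$ if $\lambda\ge1$. There is a seed of order $k$ with $\nu=k-1$.*

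*Proof.* If $\lambda=1$, take $S=4I-2J$ of order $2$, which has $g_0=0$ and $g_1=4$.

Otherwise $k\ge3$ and $k-2-\lambda\in[-1,1]$. Choose $z$ with $|z|=1$ and $\operatorname{Re}z=k-2-\lambda$, and put
$$S=(2\lambda+2)I-2J+(1+z)Z+(1+\bar z)Z^{-1}.$$
Its diagonal entries are $2\lambda$, and $1+S_{ab}\in\{-1,z,\bar z\}$ for $a\neq b$. Its eigenvalues are
$$g_0=0,\qquad g_j=2\lambda+2+2\operatorname{Re}\big((1+z)\omega^j\big)\quad(j\ne0).$$
If $\lambda>1$, then $g_j\ge2\lambda-2>0$ for $j\neq0$.

If $1/2\le\lambda<1$, then $g_1$ and $g_2$ are the numbers $3\lambda\pm\sqrt{3\lambda(2-\lambda)}$. Their sum is $6\lambda$ and their product is $6\lambda(2\lambda-1)$. For $\lambda>1/2$ both are positive. For $\lambda=1/2$ exactly one is zero, so the second alternative in the definition holds. ∎

### 5.2 Doubling

**Proposition 6.** *Let $S$ be a seed of order $k$, and let $\nu=\nu(S)$. If $r$ is sufficiently large and is the order of a real Hadamard matrix, then*
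$$N_\alpha\big(\nu(r-1)^2+2k(r-1)\big)\ge2kr(r-1).$$

*Proof.* Put $s=r-1$ and $[s]=\{1,\dots,s\}$. Implied constants may depend on $S$. We construct a PSD Hermitian matrix $\Gamma$ of order $2krs$ and rank at most $\nu s^2+2ks$, with diagonal entries $1+2\lambda=1/\alpha$ and off-diagonal entries of modulus $1$. Then $\alpha\Gamma$ is the required Gram matrix.

*Ingredients.* Let $h_0=\mathbf 1,h_1,\dots,h_s\in\{\pm1\}^r$ be the rows of a normalized Hadamard matrix.

Let $X$ be the circulant with eigenvalues $x_j=\sqrt{g_jg_{-j}}$. It is real and symmetric, since $x_j=x_{-j}\in\mathbb R$. Define the circulant $Y$ by
$$Y_{ab}=r-\sqrt{r^2-X_{ab}^2}.$$
Then all entries of $J-Y/r\pm\mathrm iX/r$ have modulus $1$. Also $0\le Y_{ab}\le X_{ab}^2/r$, so the eigenvalues $y_j$ of $Y$ satisfy $|y_j|\le y_0=O(1/r)$.

Choose $c_{pq}\in\mathbb Z_k$ for $p,q\in[s]$ so that, for every $j\ne0$, the $s\times s$ matrix $T_j=(\omega^{jc_{pq}})$ has operator norm $O(r^{3/4})$. Such a choice exists. Indeed, for independent uniform $c_{pq}$,
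$$\mathbb E\operatorname{tr}\big((T_jT_j^*)^2\big)=\sum_{p,p',q,q'}\mathbb E\,\omega^{j(c_{pq}-c_{p'q}+c_{p'q'}-c_{pq'})}\le2s^3,$$
because the terms with $p\ne p'$ and $q\ne q'$ vanish. So some choice has $\sum_{j\neq0}\|T_j\|^4\le2ks^3$.

*The matrix.* On two copies of $\mathbb C^s\otimes\mathbb C^r\otimes\mathbb C^k$, define
$$\Gamma=\begin{pmatrix}J+I\otimes I\otimes S&\Phi\\ \Phi^*&J+I\otimes I\otimes\overline S\end{pmatrix}.$$
Here, for $p,q\in[s]$ and $a,b\in[r]$, the $k\times k$ blocks of $\Phi$ are
$$\Phi_{(p,a),(q,b)}=Z^{c_{pq}}\Big(J-\frac Yr+\mathrm i\,h_q(a)h_p(b)\frac Xr\Big).$$
(The sign pattern $h_q(a)h_p(b)$ is borrowed from the weaving construction of orthogonal matrices [C].) The entries of $\Gamma$ are as required. It remains to check positivity and rank.

*Splitting.* In each copy of $\mathbb C^s\otimes\mathbb C^r$, use the orthonormal basis
$$[p,q]=e_p\otimes h_q/\sqrt r\qquad(p\in[s],\ 0\le q\le s).$$
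In this basis, the all-ones matrix in each diagonal block of $\Gamma$ has the block $rJ_k$ between $[p,0]$ and $[p',0]$ for all $p,p'$, and is zero elsewhere. By orthogonality of the $h_q$, the only possibly nonzero blocks of $\Phi$ are the following, for $p,q\in[s]$:

* $\mathrm iZ^{c_{pq}}X$, between $[p,q]$ in the first copy and $[q,p]$ in the second;
* $rJ_k-Z^{c_{pq}}Y$, between $[p,0]$ in the first copy and $[q,0]$ in the second.

All the $k\times k$ blocks are circulant, so they are diagonal in the basis $(\chi_j)$. Note that $\overline S\chi_j=g_{-j}\chi_j$. Hence $\Gamma$ is unitarily equivalent to the direct sum of the following matrices.

(a) For each $p,q\in[s]$ and $j\in\mathbb Z_k$,
$$\begin{pmatrix}g_j&\mathrm i\,\omega^{jc_{pq}}x_j\\-\mathrm i\,\omega^{-jc_{pq}}x_j&g_{-j}\end{pmatrix}.$$
This matrix has nonnegative diagonal and determinant zero, so it is PSD. The ranks of these matrices sum to $\nu s^2$.

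(b) For $j=0$, the matrix of order $2s$
$$g_0I+\begin{pmatrix}rk&rk-y_0\\rk-y_0&rk\end{pmatrix}\otimes J_s .$$
It is PSD because $0\le y_0\le rk$.

(c) For each $j\ne0$, the matrix of order $2s$
$$\begin{pmatrix}g_jI&-y_jT_j\\-y_jT_j^*&g_{-j}I\end{pmatrix}.$$
Under the first alternative in the definition of a seed, $g_{\pm j}$ are positive constants and $\|y_jT_j\|=O(r^{-1/4})$. So the matrix is PSD for large $r$. Under the second alternative $X=Y=0$, and the matrix is again PSD.

Thus $\Gamma$ is PSD, of rank at most $\nu s^2+2ks$. ∎

Hadamard matrices exist in all orders $2^a12^b$ with $a,b\ge0$. Since $\log12/\log2$ is irrational, the ratio of consecutive such orders tends to $1$. As $N_\alpha(d)$ is nondecreasing in $d$, Proposition 6 gives
$$\liminf_{d\to\infty}\frac{N_\alpha(d)}d\ge\frac{2k}{\nu}.$$
The seed of order $1$ gives the value $2$ for every $\alpha$. For $\alpha\le1/2$, Lemma 5 gives $2k/(k-1)$, with the same $k$ as in Section 4. This completes the proof of Theorem 1. ∎

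## 6. Proof of Theorem 2

All implied constants in this section are absolute.

If $\alpha\ge1/3$, then (1) gives $N_\alpha(d)\le4d+108$, which suffices. So let $\alpha<1/3$, and consider $n$ lines in $\mathbb C^d$. We may assume $n>m^2$. Then
$$\varepsilon=\frac1{\alpha^3n}\le2\alpha,\qquad \alpha^{-2}=O(\sqrt n).$$
If $\varepsilon>\varepsilon_0$, then $\alpha>\varepsilon_0/2$ and $n=O(1)$, and we are done. Otherwise apply Lemma 3, and set
$$A=W/\lambda,\qquad F=\frac{\operatorname{tr}A^2}n,\qquad w=A\mathbf 1,\qquad\mu_j=\frac{\mathbf 1^TA^j\mathbf 1}n,\qquad D=\mu_1,\qquad\Delta=\max_iw_i .$$
Then $D\le\Delta$ and $\mu_2\le\Delta D$. Part 3 of Lemma 3 gives
$$\Delta\le\big(\tfrac12+O(\alpha)\big)\alpha^{-2}. \tag{10}$$
A nonzero symmetric matrix $M$ has rank at least $(\operatorname{tr}M)^2/\operatorname{tr}M^2$. Applying this to $I-A$ and using (3),
$$n\le(1+F)(2d+1). \tag{11}$$
If $F\le1$, we are done. Assume $F>1$.

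**Step 1: bounding $D$ in terms of $F$.** The matrix $H=G-tt^T$ is PSD, and so is $\overline H$. Hence
$$\|\operatorname{Re}H\|_F^2-\|\operatorname{Im}H\|_F^2=\operatorname{tr}(H\overline H)\ge0 .$$
We have $\operatorname{Re}H=(1-\alpha)(I-A)+(\alpha J-tt^T)$ and $\|\alpha J-tt^T\|_F=O(\alpha\varepsilon n)=O(\sqrt n)$. Therefore
$$\|\operatorname{Re}H\|_F\le\big((1-\alpha)\sqrt F+O(1)\big)\sqrt n .$$
For $i\ne j$ we have $(\operatorname{Im}H_{ij})^2=\alpha^2-(\alpha-(1-\alpha)A_{ij})^2$, so
$$\|\operatorname{Im}H\|_F^2=\big(2\alpha(1-\alpha)D-(1-\alpha)^2F\big)n.$$
Comparing the two norms gives
$$D/F\le\big(1+O(F^{-1/2})\big)/\alpha. \tag{12}$$

**Step 2: testing on weighted stars.** By (2), the form $I-A$ is nonnegative on $\mathbf 1^\perp$. Evaluate it at $y-(\mathbf 1^Ty/n)\mathbf 1$, whose norm is at most $\|y\|$. For every $y\in\mathbb R^n$, this gives
$$y^TAy\le\|y\|^2+\frac2n(w^Ty)(\mathbf 1^Ty)-\frac Dn(\mathbf 1^Ty)^2. \tag{13}$$
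We use (13) three times.

First, sum it over the vectors $y=(FI+A)e_i$. Since $\operatorname{tr}A=0$ and $\operatorname{tr}A^3\ge0$, the left sides sum to at least $2F^2n$. The terms $\|y\|^2$ sum to $(F^2+F)n$. Using also $\mathbf 1^T(FI+A)^2\mathbf 1\ge n\mu_2$, we obtain
$$n(F^2-F)\le2F^2D+4F\mu_2+2\mu_3-D\mu_2. \tag{14}$$

Second, $y=w$ gives
$$\mu_3\le\mu_2+2D\mu_2-D^3. \tag{15}$$

Third, take $y=\Delta\mathbf 1-w$. Its entries lie in $[0,\Delta]$, so $y^TAy\ge0$ and $\|y\|^2\le\Delta\,\mathbf 1^Ty$. Dividing (13) by $\mathbf 1^Ty=n(\Delta-D)$ gives
$$2\mu_2\le\Delta+\Delta D+D^2. \tag{16}$$
If $\Delta=D$, then $\mu_2=D^2$ and (16) holds trivially.

Substituting (15) into (14) gives
$$n(F^2-F)\le2F^2D+(4F+2)\mu_2+3D\mu_2-2D^3 .$$
Bound $3D\mu_2$ by (16), and use $D\le\Delta$ and $\mu_2\le\Delta D$ in the first two terms. Since $F>1$,
$$n(F^2-F)\le\Delta\big(2F^2+8FD+\tfrac32D^2\big).$$
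Dividing by $F^2$ and using (10) and (12), we obtain
$$n\Big(1-\frac1F\Big)\le\Big(\frac34+O\big(\alpha+F^{-1/2}\big)\Big)\alpha^{-4}. \tag{17}$$

**Step 3: conclusion.** By (11) and (17),
$$4d+2\ge\frac{2n}{1+F}\ge\frac nF\ge n-O(\alpha^{-4}).$$
This is the first bound.

For the second bound, insert $n>m^2=(1-\alpha^2)^2\alpha^{-4}$ into (17). This gives $\frac14\le O(\alpha+F^{-1/2})$. So either $F=O(1)$, or $\alpha$ is at least a positive absolute constant. In the first case, (11) gives $n=O(d)$. In the second case, the first bound gives $n=O(d)$. ∎
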